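\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{nosep}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lmm}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Q}[Th]{Question}
\newtheorem{Rq}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\,\mathrm{d}}

\title{\textsc{Optimal quantitative orbit equivalence with $\bZ$\\ for all amenable groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every infinite amenable group is orbit equivalent to $\bZ$, and the isoperimetric profile limits the integrability of such an equivalence. Escalier came within a logarithmic factor of this limit for the diagonal products of Brieussel and Zheng. We determine the exact integrability for every finitely generated amenable group $G$ that is not virtually cyclic. For concave non-decreasing $\varphi$, there is a $\varphi$-integrable cocycle from $G$ to $\bZ$ coming from an orbit or measure equivalence if and only if $\sum_n(\varphi(n+1)-\varphi(n))/I_G(n)$ converges, where $I_G$ is the isoperimetric profile. A single orbit equivalence works for all such $\varphi$, and its inverse cocycle is bounded. The construction uses spanning trees of F{\o}lner sets and needs no tiling. We also prove that isoperimetric profiles are always doubling, and we extend the criterion to targets of polynomial growth.
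\end{abstract}

\noindent\textbf{Classification} 37A20, 20F65

\section{Introduction}

By the theorem of Ornstein and Weiss \cite{OW}, the orbits of a free probability measure-preserving action of an infinite amenable group $G$ are also the orbits of a single transformation $T$. Such a transformation arranges each orbit along a line. When $G$ is finitely generated, two quantities say how well this arrangement respects the geometry of $G$: the distance in $G$ between consecutive points of the line, and the distance along the line between points that are neighbours in $G$.

Delabie, Koivisto, Le Ma\^itre and Tessera \cite{DKLMT} measured these quantities by integrability conditions, and showed that the isoperimetric profile of $G$ constrains the second one. Escalier \cite{Esc} then treated the inverse problem. For each profile in a large family, she gave a group with that profile and a coupling with $\bZ$ meeting the constraint up to a logarithmic factor.

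In this article we solve the problem for all finitely generated amenable groups. We build a transformation $T$ for which the first quantity is bounded and the second has the best possible integrability (Theorems~\ref{Th:Tail} and~\ref{Th:Criterion}).

\subsection{Quantitative orbit equivalence}

All groups are finitely generated and come with a finite symmetric generating set not containing the identity $e$. We write $S$ for the generating set of $G$ and $|g|$ for the word length. If $G$ acts freely on a space $X$, we put $d_G(x,gx):=|g|$. For an action of $\bZ$ generated by $T$ we write $d_T$ for this distance. The letters $\varphi,\psi,\theta$ denote non-decreasing maps $\bR_+\to\bR_+$.

\begin{Def}[\cite{DKLMT}]
An \emph{orbit equivalence coupling} from $G$ to $H$ is a standard probability space $(X,\mu)$ with free measure-preserving actions of $G$ and $H$ having almost everywhere the same orbits. It is \emph{$(\varphi,\psi)$-integrable} if for all $g\in G$ and $h\in H$ there are $c_g,c_h>0$ with
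\[
\int_X\varphi\big(d_H(x,gx)/c_g\big)\dd\mu<\infty
\quad\text{and}\quad
\int_X\psi\big(d_G(x,hx)/c_h\big)\dd\mu<\infty .
\]
In place of $\psi$ we write $L^0$ when the second condition is dropped, and $L^\infty$ when each map $x\mapsto d_G(x,hx)$ is essentially bounded.
\end{Def}

A $(\varphi,L^\infty)$-integrable coupling is thus $(\varphi,\psi)$-integrable for every $\psi$. Our obstructions hold for the following more general couplings.

\begin{Def}[\cite{DKLMT}]\label{Def:ME}
A \emph{measure equivalence coupling} from $G$ to $H$ is a standard measure space $(\Omega,m)$ with commuting free measure-preserving actions of $G$ and $H$, together with fundamental domains $Y$ for $G$ and $X$ for $H$ of finite positive measure. For $g\in G$ and $x\in X$, let $\kappa(g,x)$ be the element of $H$ such that $\kappa(g,x)gx\in X$. The coupling is \emph{$(\varphi,L^0)$-integrable} if for each $g\in G$ there is $c_g>0$ with $\int_X\varphi(|\kappa(g,x)|/c_g)\dd m<\infty$.
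\end{Def}

A $(\varphi,L^0)$-integrable orbit equivalence coupling gives a $(\varphi,L^0)$-integrable measure equivalence coupling \cite[Section 2]{DKLMT}.

We call $\varphi$ \emph{quasi-concave} if there are $C,t_0\geq1$ such that $\varphi(\lambda t)\leq C\lambda\varphi(t)$ for all $\lambda\geq1$ and $t\geq t_0$. This holds if $\varphi$ is concave, if it is subadditive, or if $t/\varphi(t)$ is non-decreasing.

\subsection{Isoperimetric profile}

The Cayley graph of $G$ has an edge between $g$ and $sg$ for each $g\in G$ and $s\in S$. For a finite set $A\subset G$, let $\partial A$ be the set of edges leaving $A$. We identify it with $\{(x,s)\in A\times S: sx\notin A\}$. The \emph{isoperimetric profile} of an infinite group $G$ is
\[
I_G(t):=\max\big\{|A|/|\partial A| \ :\ 0<|A|\leq t\big\}\qquad(t\geq1),
\]
and we set $I_G(t):=I_G(1)$ for $t<1$. It satisfies $I_G(t)\leq t$ for $t\geq 1$, and it is unbounded exactly when $G$ is amenable. Changing the generating set, or using the vertex boundary, changes $I_G$ by a bounded factor. We write $f\preccurlyeq g$ if $f(t)=O(g(Ct))$ for some $C$, and $f\simeq g$ if this holds in both directions.

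If $t/\varphi(t)$ is non-decreasing, a $(\varphi,L^0)$-integrable coupling from $G$ to $H$ forces $\varphi\circ I_H\preccurlyeq I_G$ \cite[Theorem 1.1]{DKLMT}. For $H=\bZ$ this reads $\varphi\preccurlyeq I_G$, which raises the question of a converse.

\begin{Q}[{\cite[Question 1.2]{DKLMT}}]\label{Q:DKLMT}
Which amenable groups $G$ have an $(I_G,L^0)$-integrable orbit equivalence coupling to $\bZ$? Do they all?
\end{Q}

Let $\mathcal C$ be the set of unbounded maps $\rho\colon[1,\infty)\to[1,\infty)$ with $\rho(1)=1$ such that $\rho$ and $t/\rho(t)$ are non-decreasing. For each $\rho\in\mathcal C$, Brieussel and Zheng \cite{BZ} constructed a group of profile $\rho\circ\log$. Escalier used F{\o}lner tilings of these groups to prove the following.

\begin{Th}[{\cite[Theorem 1.7]{Esc}}]\label{Th:Esc}
For every $\rho\in\mathcal C$ there are a group $G$ with $I_G\simeq\rho\circ\log$ and an orbit equivalence coupling from $G$ to $\bZ$ which is $(\varphi_\varepsilon,\exp\circ\rho)$-integrable for all $\varepsilon>0$, where $\varphi_\varepsilon=(\rho\circ\log)/(\log\circ\rho\circ\log)^{1+\varepsilon}$.
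\end{Th}

Correia \cite{Cor} later showed that no $(I_G,L^0)$-integrable coupling exists when $G$ is not virtually cyclic and $I_G(2t)=O(I_G(t))$. He asked whether this doubling condition always holds. Correia and Dumoncel \cite{CD} built couplings with sharp exponents for lampshufflers and related groups. For couplings from $\bZ^n$ to $\bZ^m$ with $n>m$, Jiao \cite{Jiao} found the exact threshold among products of a power and of powers of iterated logarithms. All these constructions use the explicit structure of the groups involved.

As for the other cocycle, Georgakopoulos and Lehner \cite{GL} proved that the cube of an amenable Cayley graph has an invariant random spanning double ray (see also Tim\'ar \cite{Tim}). This bounds the distance between consecutive points, but gives no estimate in the opposite direction. For $G=\bZ^2$, Escalier and Joseph obtained an $(L^p,L^\infty)$-integrable coupling for all $p<1/2$, in unpublished work reported in \cite{Cor}.

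\subsection{Main results}

Our main construction is the following.

\begin{Th}\label{Th:Tail}
Let $G$ be an infinite finitely generated amenable group. There is an orbit equivalence coupling $(X,\mu)$ from $G$ to $\bZ=\langle T\rangle$ such that
\begin{itemize}
\item the map $x\mapsto d_G(x,Tx)$ is essentially bounded;
\item for each $g\in G$ there is $C_g>0$ such that, for all $t\geq1$,
\[
\mu\big\{x: d_T(x,gx)>t\big\}\leq C_g/I_G(t).
\]
\end{itemize}
If $G$ is neither virtually $\bZ$ nor virtually $\bZ^2$, one can take $d_G(x,Tx)\leq3$ for any prescribed generating set.
\end{Th}

No coupling has better integrability than this one, in the following sense.

\begin{Th}\label{Th:Criterion}
Let $G$ be a finitely generated amenable group that is not virtually cyclic, and let $\varphi$ be quasi-concave. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The orbit equivalence coupling of Theorem~\ref{Th:Tail} is $(\varphi,L^\infty)$-integrable.
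\item There is a $(\varphi,L^0)$-integrable measure equivalence coupling from $G$ to $\bZ$.
\item $\displaystyle\sum_{n\geq1}\frac{\varphi(n+1)-\varphi(n)}{I_G(n)}<\infty$.
\end{enumerate}
\end{Th}

The implication (iii)$\Rightarrow$(i) holds for all non-decreasing $\varphi$. The converse needs some hypothesis on $\varphi$ (Remark~\ref{Rq:Concave}). Infinite virtually cyclic groups have an $(L^\infty,L^\infty)$-integrable coupling with $\bZ$, so they have to be excluded.

For $k\geq1$ and $\varepsilon\geq0$, let $\theta_{k,\varepsilon}$ be a non-decreasing map given for large $u$ by
\[
\theta_{k,\varepsilon}(u)=\frac{u}{\log^{(1)}u\cdots\log^{(k-1)}u\,\big(\log^{(k)}u\big)^{1+\varepsilon}},
\]
where $\log^{(j)}$ is the $j$-th iterate of the logarithm.

\begin{Cor}\label{Cor:Theta}
Let $G$ be as in Theorem~\ref{Th:Criterion} and let $\theta$ be quasi-concave. Then $\varphi=\theta\circ I_G$ satisfies \textup{(i)--(iii)} if and only if $\int_1^\infty\theta(u)u^{-2}\dd u<\infty$.

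In particular, let $\rho\in\mathcal C$ and let $G$ be any group with $I_G\simeq\rho\circ\log$. One orbit equivalence coupling from $G$ to $\bZ$ is $(\theta_{k,\varepsilon}\circ\rho\circ\log,L^\infty)$-integrable for all $k\geq1$ and $\varepsilon>0$, and no measure equivalence coupling is $(\theta_{k,0}\circ\rho\circ\log,L^0)$-integrable for any $k$.
\end{Cor}

The case $k=1$ contains Theorem~\ref{Th:Esc}, with $\exp\circ\rho$ replaced by $L^\infty$. Taking $\theta(u)=u$ settles Question~\ref{Q:DKLMT}: among infinite amenable groups, only the virtually cyclic ones have such a coupling.

\paragraph{Main ingredients.}
We enumerate large F{\o}lner sets so that consecutive points are close, and so that most neighbours have close indices. The coupling is a limit of these enumerations. The key step (Proposition~\ref{Prop:Core}) splits any finite connected set into a small connected core and connected branches of controlled size, each touching the core. Iterating it from large to small scales yields a spanning tree, which we then traverse. The exactness of the criterion rests on a regularity property of $I_G$ (Theorem~\ref{Th:Reg}), deduced from the work of Breuillard, Green and Tao \cite{BGT}. This property also answers Correia's question on doubling.

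\medskip
The criterion extends to other targets. Let $\deg G$ be the degree of polynomial growth of $G$ if $G$ is virtually nilpotent, and put $\deg G:=\infty$ otherwise.

\begin{Th}\label{Th:Poly}
Let $G$ and $H$ be finitely generated amenable groups with $1\leq d:=\deg H<\deg G$, and let $\varphi$ be quasi-concave. There is a $(\varphi,L^0)$-integrable orbit equivalence coupling from $G$ to $H$ if and only if there is such a measure equivalence coupling, if and only if
\[
\sum_{n\geq1}\frac{\varphi(n+1)-\varphi(n)}{I_G(n^d)}<\infty .
\]
A single orbit equivalence coupling works for all such $\varphi$.
\end{Th}

This strengthens \cite[Corollary 1.8]{Esc}, which concerns $H=\bZ^d$. For $G=\bZ^n$ and $H=\bZ^m$ the condition becomes $\sum_k\varphi(k)k^{-1-m/n}<\infty$, and we recover the thresholds of \cite{Jiao}.

\paragraph{Structure of the paper.}
Section~\ref{Sec:Reg} proves the regularity of the profile. Section~\ref{Sec:Enum} constructs the enumerations. In Section~\ref{Sec:Coupling} we pass to the limit, prove the matching obstruction and deduce the results above. Section~\ref{Sec:Conclusion} lists what remains open.

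From now on $G$ is an infinite finitely generated amenable group and $I:=I_G$. We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$ depending only on the fixed data (groups, generating sets, coupling), and $a\asymp b$ if $a\lesssim b\lesssim a$.

\section{Regularity of the isoperimetric profile}\label{Sec:Reg}

This section is devoted to the following estimate.

\begin{Th}\label{Th:Reg}
Let $\alpha>0$ satisfy $\alpha\geq1/\deg G$. There is $C>0$ such that
\[
I(\lambda t)\leq C\lambda^\alpha I(t)\qquad\text{for all }\lambda,t\geq1 .
\]
In particular $I(2t)\lesssim I(t)$.
\end{Th}

If $G$ is virtually nilpotent of degree $D$, its balls of radius $r$ have size $\asymp r^D$ \cite{Bass,Gui}, and it is classical that $I(t)\asymp t^{1/D}$ \cite{CSC}. The theorem is then clear. For the other groups, we shrink a F{\o}lner set by intersecting it with several of its translates. The following lemma ensures that this reduces the size by a large factor.

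\begin{Lmm}\label{Lmm:BGT}
Suppose that $G$ is not virtually nilpotent. For each $K\geq1$ there is $r\geq1$ such that every finite set $A\subset G$ containing the ball of radius $r$ about $e$ satisfies $|A^2|>K|A|$.
\end{Lmm}

\begin{proof}
By \cite[Corollary 1.7]{BGT}, there is an integer $r$, depending only on $K$, such that any finite non-empty set $A$ with $|A^2|\leq K|A|$ is covered by $r$ right cosets of a virtually nilpotent subgroup. Here this subgroup has infinite index. Its coset graph is then infinite and connected, so the ball of radius $r$ meets at least $r+1$ cosets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Reg}]
Assume that $G$ is not virtually nilpotent. Choose an integer $k$ so large that $K:=(4/3)^{k-1}$ satisfies $(K/6)^\alpha\geq2(k+1)$, and let $r$ be given by Lemma~\ref{Lmm:BGT}. Let $t$ be such that $I(t)\geq4r$, and take $F$ with $|F|\leq t$ and $|\partial F|=|F|/I(t)$.

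Put $f(h):=|hF\cap F|/|F|$, so that $\sum_{h\in G}f(h)=|F|$. The function $1-f(h)=|hF\setminus F|/|F|$ is subadditive and is at most $1/I(t)$ on $S$. Hence $A:=\{f\geq3/4\}$ contains the ball of radius $r$, and $A^2\subset\{f\geq1/2\}$ has at most $2|F|$ elements. By the lemma $|A|\leq2|F|/K$, and so
\[
\sum_{h\in G}f(h)^k\leq|A|+(3/4)^{k-1}|F|\leq3|F|/K .
\]

For $\mathbf g=(g_1,\dots,g_k)\in G^k$ let $F_{\mathbf g}:=F\cap Fg_1\cap\dots\cap Fg_k$. A given point lies in $Fg$ for exactly $|F|$ values of $g$, and two points $x,y$ both lie in $Fg$ for exactly $|F|f(yx^{-1})$ values. Therefore
\[
\sum_{\mathbf g}|F_{\mathbf g}|=|F|^{k+1},\qquad
\sum_{\mathbf g}|F_{\mathbf g}|^2=\sum_{x,y\in F}\big(|F|f(yx^{-1})\big)^k\leq\frac{3|F|^{k+2}}{K}.
\]
An edge leaving $F_{\mathbf g}$ leaves one of the $k+1$ sets that we intersect. Counting each case separately gives
\[
\sum_{\mathbf g}|\partial F_{\mathbf g}|\leq(k+1)|F|^k|\partial F|=(k+1)|F|^{k+1}/I(t).
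\]
By Markov's inequality, the sets with $|F_{\mathbf g}|\leq6|F|/K$ contribute at least half of $\sum_{\mathbf g}|F_{\mathbf g}|$. One of them is thus non-empty with $|F_{\mathbf g}|/|\partial F_{\mathbf g}|\geq I(t)/(2k+2)$.

Setting $\lambda_0:=K/6>1$, we have shown that $I(t)\leq\lambda_0^\alpha I(t/\lambda_0)$ for all large $t$. By iteration and monotonicity, there is $t_*$ such that $I(\lambda t)\leq(\lambda_0\lambda)^\alpha I(t)$ for all $\lambda\geq1$ and $t\geq t_*$. Enlarging the constant covers $1\leq t\leq t_*$.
\end{proof}

We record two consequences.

\begin{Cor}\label{Cor:Reg}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\deg G\geq3$, there is $c_0\in(0,1]$ such that $|\partial A|\geq c_0|A|^{2/3}$ for all finite $A\subset G$.
\item If $1\leq d<\deg G$, then $\displaystyle\int_1^L\frac{\mathrm dt}{I(t^d)}\lesssim\frac{L}{I(L^d)}$ for all $L\geq1$.
\end{enumerate}
\end{Cor}

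\begin{proof}
For (a), take $\alpha=1/3$ and $t=1$ in Theorem~\ref{Th:Reg}. For (b), choose an admissible $\alpha<1/d$ and integrate the inequality $1/I(t^d)\lesssim(L/t)^{\alpha d}/I(L^d)$.
\end{proof}

\section{Enumerations of F{\o}lner sets}\label{Sec:Enum}

An \emph{enumeration} is a finite sequence $\mathbf x=(x_1,\dots,x_M)$ of distinct elements of $G$. We say that an index $i$ is \emph{$t$-bad} if some neighbour of $x_i$ does not belong to $\{x_j:|j-i|\leq t\}$. We denote by $q_{\mathbf x}(t)$ the proportion of $t$-bad indices. Our goal in this section is the finite form of Theorem~\ref{Th:Tail}.

\begin{Th}\label{Th:Enum}
There are a constant $R$ and enumerations $\mathbf x^n$, of lengths tending to infinity, whose consecutive points are at distance at most $R$ and which satisfy
\[
\limsup_{n\to\infty}q_{\mathbf x^n}(t)\lesssim1/I(t)\qquad(t\geq1).
\]
If $\deg G\geq3$ one can take $R=3$.
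\end{Th}

Let us explain the difficulty. To make few indices bad, we want sets with small boundary to be intervals of the enumeration. To keep the steps bounded, we must travel from one such set to the next, using up points on the way. We therefore reserve at each scale a connected set of points for travelling, and we have to show that it can be taken as small as the boundaries.

Connectedness always refers to the subgraph induced by the Cayley graph. For a connected set $U$, we write $d_U$ for the path metric of this subgraph and $B_U(y,r)$ for its closed balls. For disjoint sets $A,A'$, let $E(A,A')$ be the number of edges between them.

\subsection{Partitions into connected sets}

We begin with an averaging over translates, as in the quasi-tiling arguments of Ornstein and Weiss.

\begin{Lmm}\label{Lmm:Peel}
Let $t\geq1$. Every finite non-empty set $W\subset G$ contains a non-empty connected set $A$ with $|A|\leq t$ and $E(A,W\setminus A)\leq|A|/I(t)$.
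\end{Lmm}

\begin{proof}
Take $F$ with $|F|\leq t$ and $|\partial F|=|F|/I(t)$, and put $A_g:=W\cap Fg$. Then $\sum_g|A_g|=|W||F|$. An edge from $A_g$ to $W\setminus A_g$ is a pair $(x,s)$ with $x\in W$ and $(xg^{-1},s)\in\partial F$. Hence $\sum_gE(A_g,W\setminus A_g)\leq|W||\partial F|$, and some non-empty $A_g$ satisfies the required inequality. Both sides of this inequality are additive over the connected components of $A_g$, so one component satisfies it too.
\end{proof}

The next lemma also bounds the pieces from below. This is what will make them cheap to connect.

\begin{Lmm}\label{Lmm:Partition}
Let $t\geq1$, let $J:=I(t)$, and let $U$ be a finite connected set with $|U|\geq J$. Then $U$ has a partition into connected sets $P$ with $J\leq|P|\leq2t$, such that at most $|U|/J$ edges join distinct pieces.
\end{Lmm}

\begin{proof}
Apply Lemma~\ref{Lmm:Peel} repeatedly to what remains of $U$. We get a partition into connected sets $A_1,A_2,\dots$ of size at most $t$, such that at most $|A_i|/J$ edges join $A_i$ to later sets. In all, at most $|U|/J$ edges join distinct sets.

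Call $A_i$ \emph{small} if $|A_i|<J$. A small set has fewer than one edge to later sets, so it has none. Since $U$ is connected and $|U|\geq J$, each small set is adjacent to some other set. That set is earlier, and hence is not small. Merge each small set with one such neighbour. A set $A_i$ receives at most $|A_i|/J$ small sets, each of size less than $J$, so its size at most doubles.
\end{proof}

\subsection{Cores and branches}

In this subsection we assume $\deg G\geq3$, and $c_0$ is the constant of Corollary~\ref{Cor:Reg}(a).

\begin{Prop}\label{Prop:Core}
There is $C_1\geq1$ with the following property. Let $t$ be such that $I(t)\geq1$, let $U\subset G$ be finite and connected, and let $u\in U$. There are a connected set $B$ with $u\in B\subset U$, and a partition $\mathcal V$ of $U\setminus B$ into connected sets of size at most $2t$, each adjacent to $B$, such that
\[
|B|+\sum_{V\in\mathcal V}|\partial V|\leq C_1\Big(\frac{|U|}{I(t)}+|\partial U|\Big).
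\]
\end{Prop}

We call $B$ the \emph{core} and the members of $\mathcal V$ the \emph{branches}. The core has to lie inside $U$, whose shape is arbitrary. We first show that a long path in $U$ is surrounded either by much volume or by much boundary.

\begin{Lmm}\label{Lmm:Tube}
There is $c_1>0$ with the following property. Let $U$ be finite and connected, let $r\geq1$ be an integer, and let $y\in U$ be at $d_U$-distance $r$ from some point of $U$. Then $Y:=B_U(y,r)$ satisfies
\[
|Y|/r^2+E(Y,G\setminus U)\geq c_1r .
\]
\end{Lmm}

\begin{proof}
Set $a:=\big(c_0/(14|S|)\big)^3$ and $\eta:=c_0a^{2/3}/2$, so that $\eta=7|S|a$. Write $b(A):=E(A,G\setminus U)$ for $A\subset U$. Let $y=y_0,\dots,y_r$ be a geodesic of $U$ and let $m:=\lfloor r/2\rfloor$. The balls $B_U(y_i,k)$ with $0\leq i,k\leq m$ are contained in $Y$.

Suppose first that for each $i\in\{0,\dots,m\}$ there is $k_i\in\{0,\dots,m\}$ with $b(B_U(y_i,k_i))\geq\eta(k_i+1)$. Go through the indices in order of decreasing $k_i$, and select $i$ if $|i-j|>k_i+k_j$ for all $j$ already selected. Every index is within $2k_j$ of a selected index $j$, so $m+1\leq\sum_j(4k_j+1)$, the sum being over selected indices. The selected balls are disjoint because $d_U(y_i,y_j)=|i-j|$. Thus
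\[
b(Y)\geq\eta\sum_j(k_j+1)\geq\eta(m+1)/4\geq\eta r/8 .
\]

Otherwise there is $i$ such that the balls $B_k:=B_U(y_i,k)$ satisfy $b(B_k)<\eta(k+1)$ for all $k\leq m$. We show by induction that $|B_k|\geq a(k+1)^3$ for $k\leq m$. This is clear for $k=0$. An edge leaving $B_k$ ends either outside $U$ or in $B_{k+1}\setminus B_k$. So if the bound holds for some $k<m$, then
\[
|S|\big(|B_{k+1}|-|B_k|\big)\geq c_0|B_k|^{2/3}-\eta(k+1)\geq\eta(k+1)^2=7|S|a(k+1)^2 .
\]
Since $(k+2)^3-(k+1)^3\leq7(k+1)^2$, the bound holds for $k+1$. Hence $|Y|\geq a(m+1)^3\geq ar^3/8$. We may take $c_1:=\min(a,\eta)/8$.
\end{proof}

\begin{Lmm}\label{Lmm:Net}
Let $U$ be finite and connected, let $u\in U$, and let $r\geq1$ be an integer. There is a connected set $B_0$ with $u\in B_0\subset U$, such that every point of $U$ is within $d_U$-distance $2r$ of $B_0$, and
\[
|B_0|\leq1+\frac3{c_1}\Big(\frac{|U|}{r^2}+|\partial U|\Big).
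\]
\end{Lmm}

\begin{proof}
Start from $\{u\}$. As long as some point of $U$ is at $d_U$-distance more than $2r$ from the current set, choose a point $y$ at distance exactly $2r+1$, and add a geodesic of $U$ joining $y$ to the set. Each step adds $2r+1\leq3r$ points. The chosen points are at mutual distance more than $2r$, so the balls $B_U(y,r)$ are disjoint. Summing Lemma~\ref{Lmm:Tube} over these balls shows that there are at most $(|U|/r^2+|\partial U|)/(c_1r)$ steps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Core}]
Put $J:=I(t)$ and $w:=|U|/J+|\partial U|$, and note that $w\geq1$. If $|U|<J$, take $B=\{u\}$ and let $\mathcal V$ consist of the components of $U\setminus\{u\}$. They have size less than $J\leq t$, and the quantity to bound is at most $1+|S|+|\partial U|\lesssim w$.

Assume now $|U|\geq J$, and let $P_1,\dots,P_N$ be the partition of Lemma~\ref{Lmm:Partition}. Then $\sum_i|\partial P_i|\leq2w$. Each piece has at least $J$ points, and so at least $c_0J^{2/3}$ boundary edges. It follows that
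\[
N\leq\frac{2w}{c_0J^{2/3}} .
\]
Let $B_0$ be given by Lemma~\ref{Lmm:Net} with $r:=\lceil J^{1/2}\rceil$. Since $r^2\geq J$, we have $|B_0|\lesssim w$. For each $i$, add to $B_0$ a path in $U$ of length at most $2r$ joining a point of $P_i$ to $B_0$. Call the resulting connected set $B$. Since $r\leq2J^{2/3}$,
\[
|B|\leq|B_0|+2rN\lesssim w .
\]

Let $\mathcal V$ consist of the connected components of the sets $P_i\setminus B$. They have size at most $2t$. Each of them is adjacent to $B$, because $P_i$ is connected and meets $B$. Finally, an edge leaving a component of $P_i\setminus B$ either leaves $P_i$ or ends in $B$. Hence $\sum_{V}|\partial V|\leq\sum_i|\partial P_i|+|S||B|\lesssim w$.
\end{proof}

\subsection{From trees to enumerations}

We use the classical traversal showing that the cube of a tree is Hamiltonian \cite{Sek,Kar}. A vertex counts as one of its own descendants.

\begin{Lmm}\label{Lmm:Tree}
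The vertices of a finite rooted tree can be listed so that consecutive vertices are at distance at most $3$ and the descendants of each vertex form an interval.
\end{Lmm}

\begin{proof}
For a vertex $v$ with children $w_1,\dots,w_k$, define inductively a list $L(v)$ of its descendants:
\[
L(v):=\begin{cases}
v,L(w_1),\dots,L(w_k)&\text{if $v$ has even depth,}\\
L(w_1),\dots,L(w_k),v&\text{if $v$ has odd depth.}
\end{cases}
\]
If $v$ is not a leaf, the end of $L(v)$ opposite to $v$ is $w_k$ in the first case and $w_1$ in the second. So both ends of $L(v)$ are within distance $1$ of $v$, and the step between $v$ and the list next to it has length at most $2$. The step from $L(w_i)$ to $L(w_{i+1})$ either starts at $w_i$ or ends at $w_{i+1}$, so it has length at most $3$. The list of the root is as required.
\end{proof}

We now iterate Proposition~\ref{Prop:Core}. Hanging pieces from a central part by single edges is also the scheme of the star decompositions of \cite{EEST}, where the quantity under control is the radius instead of the volume.

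\begin{proof}[Proof of Theorem~\ref{Th:Enum} when $\deg G\geq3$]
Let $\Lambda:=2C_1$, and for $k\geq0$ let $t_k$ be the least positive integer with $I(t_k)\geq\Lambda^k$. Fix $n\geq1$. There is a non-empty connected set $F$ with $|F|\leq t_n$ and $|\partial F|\leq\Lambda^{-n}|F|$, namely a suitable component of a set realising $I(t_n)$. In particular $|F|\geq\Lambda^n$. Choose a root in $F$.

We define families $\cU_n,\dots,\cU_0$ of disjoint rooted connected sets, starting from $\cU_n:=\{F\}$. Given $\cU_{k+1}$, apply Proposition~\ref{Prop:Core} with $t=t_k$ to each $U\in\cU_{k+1}$ and its root. Denote the core by $B_U$, and root each branch at a point adjacent to $B_U$. Let $\cU_k$ be the family of all these branches. Its members have size at most $2t_k$.

Put $\beta_k:=\sum_{V\in\cU_k}|\partial V|$ and $\gamma_k:=\sum_{U\in\cU_{k+1}}|B_U|$, with $\gamma_n:=0$. Summing the estimate of the proposition gives
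\[
\beta_k+\gamma_k\leq C_1\big(\Lambda^{-k}|F|+\beta_{k+1}\big)\qquad(0\leq k<n).
\]
Since $\beta_n\leq\Lambda^{-n}|F|$ and $\Lambda=2C_1$, downward induction yields
\begin{equation}\label{eq:beta}
\beta_k+\gamma_k\leq2C_1\Lambda^{-k}|F|\qquad(0\leq k\leq n).
\end{equation}

Next we build a spanning tree of $F$ out of edges of the Cayley graph. Take a spanning tree of each core and of each member of $\cU_0$. For each branch $V$ of a set $U$, add one edge from the root of $V$ to $B_U$. This is the only edge of the tree that leaves $V$, so $V$ is exactly the set of descendants of its root. Let $\mathbf x^n$ be the enumeration of $F$ given by Lemma~\ref{Lmm:Tree}. Its steps have length at most $3$, and each member of each $\cU_k$ is an interval.

If a point lies in a member of $\cU_k$ together with all its neighbours, its index is not $2t_k$-bad. Any other point of $F$ either lies in a core counted by some $\gamma_j$ with $j\geq k$, or is the origin of an edge counted by $\beta_k$. By \eqref{eq:beta}, for $k\leq n$,
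\[
q_{\mathbf x^n}(2t_k)\leq\frac1{|F|}\sum_{j=k}^n(\beta_j+\gamma_j)\leq4C_1\Lambda^{-k}.
\]
Given $t\geq2t_0$, let $k$ be the largest integer with $2t_k\leq t$. Then $I(t/2)<\Lambda^{k+1}$, so $\Lambda^{-k}\lesssim1/I(t)$ by Theorem~\ref{Th:Reg}. Hence $q_{\mathbf x^n}(t)\lesssim1/I(t)$ for all $n\geq k$. For $t<2t_0$ the bound is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Enum} when $\deg G\leq2$]
By the formula of Bass and Guivarc'h \cite{Bass,Gui}, the group $G$ has a finite index subgroup $L\cong\bZ^D$ with $D=\deg G\in\{1,2\}$. Write $G=\bigsqcup_{i=0}^{m-1}g_iL$. Sending $g_i\cdot(a,b)$ to $(ma+i,b)$, with $b$ omitted if $D=1$, defines a bi-Lipschitz bijection $\pi\colon G\to\bZ^D$.

List the cube $\{0,\dots,2^n-1\}^D$ in increasing order if $D=1$, and along the Hilbert curve if $D=2$. Consecutive points are adjacent, and each dyadic subcube is an interval. Let $\mathbf x^n$ be the preimage of this list under $\pi$. Its steps are bounded. An index $i$ can be $2^{kD}$-bad only if $\pi(x_i)$ is within bounded distance of the complement of its dyadic cube of side $2^k$. So $q_{\mathbf x^n}(2^{kD})\lesssim2^{-k}$ for $k\leq n$, and we conclude because $I(t)\asymp t^{1/D}$.
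\end{proof}

\section{Coupling with \texorpdfstring{$\bZ$}{Z}}\label{Sec:Coupling}

We first turn the enumerations into a coupling. We then prove a lower bound valid for every coupling, and compare the two.

\subsection{Passing to the limit}

Couplings obtained as limits of maps between finite sets appear in \cite{DKT}. We give a direct proof of the case we need. Extend an enumeration $\mathbf x=(x_1,\dots,x_M)$ by $x_i:=x_1$ for $i<1$ and $x_i:=x_M$ for $i>M$. Let $p_{\mathbf x}(j,r)$ be the proportion of $i\in\{1,\dots,M\}$ such that $|x_{i+j}x_i^{-1}|>r$.

\begin{Prop}\label{Prop:Limit}
Let $\mathbf x^n$ be enumerations whose lengths $M_n$ tend to infinity, and set $p(j,r):=\limsup_np_{\mathbf x^n}(j,r)$ and $q(t):=\limsup_nq_{\mathbf x^n}(t)$. Assume that $p(1,r)\to0$ as $r\to\infty$ and $q(t)\to0$ as $t\to\infty$. Then there is an orbit equivalence coupling $(X,\mu)$ from $G$ to $\bZ=\langle T\rangle$ such that, for all $j\in\bZ$, $s\in S$ and $r,t\geq1$,
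\[
\mu\{x:d_G(x,T^jx)>r\}\leq p(j,r),\qquad\mu\{x:d_T(x,sx)>t\}\leq q(t).
\]
\end{Prop}

\begin{proof}
On the Polish space $\{\omega\in G^{\bZ}:\omega(0)=e\}$, consider the homeomorphism $\sigma$ given by $(\sigma\omega)(j):=\omega(j+1)\omega(1)^{-1}$. Let $\nu_n$ be the law of the sequence $j\mapsto x^n_{i+j}(x^n_i)^{-1}$, where $i$ is uniform in $\{1,\dots,M_n\}$. Applying $\sigma$ replaces $i$ by $i+1$, so $\|\sigma_*\nu_n-\nu_n\|\leq2/M_n$ in total variation. Since $p(j,|j|r)\leq|j|\,p(1,r)$, the laws of each coordinate are tight, and hence so is $(\nu_n)$. Let $\nu$ be a weak limit point. It is $\sigma$-invariant.

Events depending on finitely many coordinates are open and closed, so their probabilities pass to the limit. Thus $\omega$ is $\nu$-almost surely injective, and
\[
\nu\{|\omega(j)|>r\}\leq p(j,r),\qquad\nu\big\{S\not\subset\{\omega(j):|j|\leq t\}\big\}\leq q(t).
\]
In particular $S\subset\omega(\bZ)$ almost surely. By invariance, $S\omega(i)\subset\omega(\bZ)$ for all $i$ almost surely. So $\nu$ is carried by the set $\mathcal W$ of bijections $\omega\colon\bZ\to G$ with $\omega(0)=e$.

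Let $G$ act freely on a standard probability space $(Z,\zeta)$, preserving the measure. Put $X:=\mathcal W\times Z$, $\mu:=\nu\otimes\zeta$ and $T(\omega,z):=(\sigma\omega,\omega(1)z)$. Then $T$ is invertible, preserves $\mu$, and satisfies $T^j(\omega,z)=(\sigma^j\omega,\omega(j)z)$. Define
\[
g\cdot(\omega,z):=T^{\omega^{-1}(g)}(\omega,z).
\]
This is an action of $G$, because $(\sigma^i\omega)^{-1}(h)=\omega^{-1}(h\omega(i))-i$. It preserves $\mu$, since each $g$ acts by a bijection that is piecewise a power of $T$. It is free because it factors onto $Z$. As $\omega$ is a bijection, $T$ acts freely and has the same orbits as $G$. Finally, at $x=(\omega,z)$ we have $d_G(x,T^jx)=|\omega(j)|$ and $d_T(x,sx)=|\omega^{-1}(s)|$, which gives the two bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Tail}]
Apply Proposition~\ref{Prop:Limit} to the enumerations of Theorem~\ref{Th:Enum}. We get $d_G(x,Tx)\leq R$ almost everywhere, and $\mu\{d_T(x,sx)>t\}\lesssim1/I(t)$ for $s\in S$. For $g\neq e$, the distance $d_T(x,gx)$ is at most a sum of $|g|$ terms, each distributed as $d_T(x,sx)$ for some $s\in S$. Hence $\mu\{d_T(x,gx)>t\}\lesssim|g|/I(t/|g|)$ for $t\geq|g|$, and Theorem~\ref{Th:Reg} concludes.
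\end{proof}

When $\deg G=1$, our enumerations have $q(t)=0$ for large $t$, so the coupling is $(L^\infty,L^\infty)$-integrable.

\subsection{The obstruction}

Let $d\geq1$ be an integer and put $J(t):=I(t^d)$. We study the condition
\begin{equation}\label{eq:Sum}
\sum_{n\geq1}\frac{\varphi(n+1)-\varphi(n)}{J(n)}<\infty .
\end{equation}
By Theorem~\ref{Th:Reg} we have $J(n+1)\asymp J(n)$. Write $1/J(n+1)=\sum_{k>n}\big(1/J(k)-1/J(k+1)\big)$ and exchange the sums. This shows that \eqref{eq:Sum} is equivalent to
\begin{equation}\label{eq:Sum2}
\sum_{k\geq1}\varphi(k)\Big(\frac1{J(k)}-\frac1{J(k+1)}\Big)<\infty .
\end{equation}
In particular the condition is unchanged if $\varphi$ is replaced by a map that agrees with it up to a bounded factor near infinity.

\begin{Prop}\label{Prop:Obstruction}
Let $1\leq d=\deg H<\deg G$ and let $\varphi$ be quasi-concave. If there is a $(\varphi,L^0)$-integrable measure equivalence coupling from $G$ to $H$, then \eqref{eq:Sum} holds.
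\end{Prop}

We prove an inequality at each scale and then integrate over the scales. The first step is a truncated form of the monotonicity argument of \cite{DKLMT}. For $\bZ^n$ and iterated logarithms, a summation over scales was carried out by Jiao \cite{Jiao}.

\begin{Lmm}\label{Lmm:Scale}
For every measure equivalence coupling from $G$ to a finitely generated group $H$, we have
\[
\sum_{s\in S}\int_X\min\Big(1,\frac{|\kappa(s,x)|}{I_H(t)}\Big)\dd m(x)\gtrsim\frac1{I(t)}\qquad(t\geq1).
\]
\end{Lmm}

\begin{proof}
We keep the notation of Definition~\ref{Def:ME}. Replacing $Y$ by a $G$-translate, we may assume that $Z:=X\cap Y$ has positive measure. Take $F\subset H$ with $|F|\leq t$ and $|\partial F|=|F|/I_H(t)$, and let $W:=\bigsqcup_{h\in F}h^{-1}X$. For $x\in X$ and $h\in F$, the point $sh^{-1}x$ belongs to $W$ if and only if $\kappa(s,x)h\in F$. Since $|h'F\setminus F|\leq|h'|\,|\partial F|$ for all $h'\in H$, we get
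\begin{equation}\label{eq:Upper}
m\{w\in W:sw\notin W\}=\int_X|\kappa(s,x)F\setminus F|\dd m\leq|F|\int_X\min\Big(1,\frac{|\kappa(s,x)|}{I_H(t)}\Big)\dd m .
\end{equation}

For $w\in\Omega$ put $A_w:=\{g\in G:gw\in W\}$. The function $|A_w|$ is $G$-invariant, and its integral over any fundamental domain for $G$ equals $m(W)=|F|m(X)$. Each $h^{-1}Y$ is such a domain. So the integral of $|A_w|$ over $\bigsqcup_{h\in F}h^{-1}Z$ is at most $|F|^2m(X)$. This set is contained in $W$ and has measure $|F|m(Z)$. Let $K:=2m(X)/m(Z)$. By Markov's inequality, the set $W':=\{w\in W:|A_w|\leq Kt\}$ has measure at least $|F|m(Z)/2$. Therefore
\[
\sum_{s\in S}m\{w\in W:sw\notin W\}=\int_Y|\partial A_y|\dd m\geq\int_{\{y\in Y:|A_y|\leq Kt\}}\frac{|A_y|}{I(Kt)}\dd m=\frac{m(W')}{I(Kt)} .
\]
Compare with \eqref{eq:Upper}, and use $I(Kt)\lesssim I(t)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Obstruction}]
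Let $C,t_0$ be as in the definition of quasi-concavity. The map $t\mapsto\inf_{u\geq t_0}\varphi(u)(1+t/u)$ is concave, continuous and non-decreasing on $\bR_+$, and it lies between $\varphi/C$ and $2\varphi$ on $[t_0,\infty)$. So we may assume that $\varphi$ itself is concave and continuous. We may then take $c_s=1$ in the definition of integrability.

Put $P(t):=\sum_{s\in S}m\{x\in X:|\kappa(s,x)|>t\}$ and let $L\geq1$. Since $I_H(t)\asymp t^{1/d}$, there is $t\asymp L^d$ with $I_H(t)\geq L$. Lemma~\ref{Lmm:Scale}, Theorem~\ref{Th:Reg} and Corollary~\ref{Cor:Reg}(b) give
\begin{equation}\label{eq:Compare}
\int_0^LP(t)\dd t=\sum_{s\in S}\int_X\min\big(L,|\kappa(s,x)|\big)\dd m\gtrsim\frac L{J(L)}\gtrsim\int_1^L\frac{\mathrm dt}{J(t)} .
\end{equation}
The right derivative $\varphi'$ is non-negative and non-increasing. So for each $v>0$, the set $\{\varphi'>v\}$ is empty or is an interval starting at $0$. Apply \eqref{eq:Compare} to these intervals and integrate over $v$. We obtain
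\[
\int_1^\infty\frac{\varphi'(t)}{J(t)}\dd t\lesssim\int_0^\infty\varphi'(t)P(t)\dd t=\sum_{s\in S}\int_X\big(\varphi(|\kappa(s,x)|)-\varphi(0)\big)\dd m<\infty .
\]
As $J(t)\asymp J(n)$ on $[n,n+1]$, this is \eqref{eq:Sum}.
\end{proof}

\subsection{Integrability of the coupling}

For an integer-valued measurable function $u\geq0$ on $(X,\mu)$ and any non-decreasing $\varphi$, we have
\begin{equation}\label{eq:Layer}
\int_X\varphi(u)\dd\mu\leq\varphi(1)+\sum_{n\geq1}\big(\varphi(n+1)-\varphi(n)\big)\,\mu\{u>n\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Th:Criterion}]
Assertion (i) implies (ii). Since $G$ is not virtually cyclic, $\deg G>1$, and Proposition~\ref{Prop:Obstruction} with $H=\bZ$ shows that (ii) implies (iii). If (iii) holds, apply \eqref{eq:Layer} to $u(x)=d_T(x,gx)$ and use Theorem~\ref{Th:Tail}. As moreover $d_G(x,T^jx)\leq R|j|$, we get (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Theta}]
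The map $\theta\circ I$ is quasi-concave by Theorem~\ref{Th:Reg} with $\alpha=1$. Since $I(k+1)\lesssim I(k)$, we have for large $k$
\[
\theta(I(k))\Big(\frac1{I(k)}-\frac1{I(k+1)}\Big)\asymp\int_{I(k)}^{I(k+1)}\frac{\theta(u)}{u^2}\dd u .
\]
The first assertion follows from the form \eqref{eq:Sum2} of the criterion.

If $I\simeq\rho\circ\log$ with $\rho\in\mathcal C$, then $G$ is amenable and not virtually cyclic. Both $I$ and $\rho\circ\log$ are doubling, so they agree up to a bounded factor near infinity. The same is then true of $\theta_{k,\varepsilon}\circ I$ and $\theta_{k,\varepsilon}\circ\rho\circ\log$. Finally, $\theta_{k,\varepsilon}$ is quasi-concave, and $\int_1^\infty\theta_{k,\varepsilon}(u)u^{-2}\dd u$ converges if and only if $\varepsilon>0$.
\end{proof}

\begin{Rq}\label{Rq:Concave}
The implication (ii)$\Rightarrow$(iii) fails for some non-decreasing $\varphi$. Let $G=\bZ^2$ and $\ell_k:=2^{k^2}$. Enumerate a square of side $\ell_{k+1}$ by cutting it into squares of side $\ell_k$, listing these column by column, and enumerating each of them recursively. Two neighbours in the same square of side $\ell_{k+1}$ have indices differing by less than $\tau_k:=2\ell_k\ell_{k+1}$. So Proposition~\ref{Prop:Limit} applies, with $q(\tau_k)\leq4/\ell_{k+1}$ and $p(1,2\ell_k)\leq\ell_k^{-2}$.

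Let $\varphi(t):=\sum_{k:\,\tau_k<t}\tau_k^{1/2}$. The series in (iii) diverges, since $I(t)\asymp t^{1/2}$. On the other hand $\sum_k\tau_k^{1/2}/\ell_{k+1}<\infty$, so $\varphi(d_T(x,sx))$ is integrable for $s\in S$ by \eqref{eq:Layer}. The coupling is thus $(\varphi,L^0)$-integrable, with $c_g=|g|$.
\end{Rq}

\subsection{Targets of polynomial growth}

To prove Theorem~\ref{Th:Poly}, we compose our coupling with a coupling from $\bZ$ to $H$ in which $j$ steps of the transformation typically move a point by at most $|j|^{1/d}$.

\begin{Lmm}\label{Lmm:Holder}
Let $H$ have polynomial growth of degree $d\geq1$. There is an orbit equivalence coupling $(X',\mu')$ between $H$ and $\bZ=\langle T'\rangle$ such that, for all $j\in\bZ$ and $r\geq1$,
\[
\mu'\{x':d_H(x',T'^jx')>r\}\lesssim|j|/r^d .
\]
\end{Lmm}

\begin{proof}
The counting measure on $H$ is doubling, so we may use Christ's dyadic cubes \cite[Theorem 11]{Chr}. There are $\Lambda>1$, $\eta>0$ and partitions $\mathcal Q_k$ of $H$, for $k\geq0$, each refining the next, with the following properties. Every $Q\in\mathcal Q_k$ has diameter $\lesssim\Lambda^k$ and contains a ball of radius $\gtrsim\Lambda^k$, so that $|Q|\asymp\Lambda^{kd}$. Moreover, the proportion of points of $Q$ with a neighbour outside $Q$ is $\lesssim\Lambda^{-\eta k}$.

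Let $\mathbf x^n$ enumerate a cube of $\mathcal Q_n$ in such a way that every subcube is an interval. For $k\leq n$, the points $x_i$ and $x_{i+j}$ lie in the same cube of $\mathcal Q_k$ except for a proportion $\lesssim|j|\Lambda^{-kd}$ of the indices. Hence $p(j,r)\lesssim|j|/r^d$. The last property of the cubes shows that $q(t)\to0$. We conclude by Proposition~\ref{Prop:Limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Poly}]
By Proposition~\ref{Prop:Obstruction}, it remains to build an orbit equivalence coupling that is $(\varphi,L^0)$-integrable whenever \eqref{eq:Sum} holds. Take $(X,\mu,T)$ from Theorem~\ref{Th:Tail} and $(X',\mu',T')$ from Lemma~\ref{Lmm:Holder}. Define integers $a(g,x)$ and $b(h,x')$ by $gx=T^{a(g,x)}x$ and $hx'=T'^{b(h,x')}x'$. On $(X\times X',\mu\otimes\mu')$ set
\[
g(x,x'):=\big(gx,T'^{a(g,x)}x'\big),\qquad h(x,x'):=\big(T^{b(h,x')}x,hx'\big).
\]
These are free measure-preserving actions of $G$ and $H$, and both have the orbits of $T\times T'$.

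Fix $g\in G$. The $H$-distance between $(x,x')$ and $g(x,x')$ is $u(x,x'):=d_H(x',T'^{a(g,x)}x')$. By Fubini's theorem and Lemma~\ref{Lmm:Holder}, for $r\geq1$,
\[
\mu\otimes\mu'\{u>r\}\lesssim\int_X\min\Big(1,\frac{|a(g,x)|}{r^d}\Big)\dd\mu\leq\frac1{r^d}\Big(1+C_g\int_1^{r^d}\frac{\mathrm dt}{I(t)}\Big).
\]
Corollary~\ref{Cor:Reg}(b) with exponent $1$, together with $I(r^d)\leq r^d$, bounds the right-hand side by a constant times $(1+C_g)/I(r^d)$. We conclude with \eqref{eq:Layer}.
\end{proof}

\section{Conclusion and open problems}\label{Sec:Conclusion}

\subsection{Optimality and prescribed actions}

Theorem~\ref{Th:Criterion} describes, for each amenable group that is not virtually cyclic, all pairs $(\varphi,\psi)$ with $\varphi$ quasi-concave that a coupling to $\bZ$ can achieve: $\varphi$ must satisfy (iii), and $\psi$ is arbitrary. Escalier asked in \cite[Section 5.1]{Esc} whether the logarithmic loss in Theorem~\ref{Th:Esc} comes from the tiling method. Corollary~\ref{Cor:Theta} shows that it does not, since no coupling allows $\varepsilon=0$.

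Our action of $G$ arises as a weak limit, and our trees are built from large scales to small ones. The proof therefore does not apply to an action given in advance.

\begin{Q}
Let $G$ be amenable and not virtually cyclic. Does every free ergodic probability measure-preserving action of $G$ admit a transformation $T$ as in Theorem~\ref{Th:Tail}?
\end{Q}

\subsection{Other targets}

In Theorem~\ref{Th:Poly} we do not try to optimise the cocycle from $H$ to $G$. For integer lattices, the couplings of \cite{Jiao} control both directions. For targets of superpolynomial growth, Lemma~\ref{Lmm:Scale} still gives a lower bound at every scale, but we have no matching construction.

\begin{Q}
For which amenable groups $H$ is the existence of a $(\varphi,L^0)$-integrable orbit equivalence coupling from $G$ to $H$ determined by $\varphi$, $I_G$ and $I_H$?
\end{Q}

\section*{Notations Index}
\begin{description}
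\item[$\lesssim$, $\asymp$] Inequality and equality up to a multiplicative constant.
\item[$\partial A$, $E(A,A')$] Edges leaving $A$; number of edges between $A$ and $A'$.
\item[$d_G$, $d_T$] Distances along the orbits of $G$ and of $T$.
\item[$d_U$, $B_U(y,r)$] Path metric and balls of a connected set $U$.
\item[$\deg G$] Growth degree, infinite if $G$ is not virtually nilpotent.
\item[$I=I_G$] Isoperimetric profile of $G$.
\item[$\kappa$] Cocycle of a measure equivalence coupling (Definition~\ref{Def:ME}).
\item[$p_{\mathbf x}$, $q_{\mathbf x}$] Proportions of long displacements and of bad indices in $\mathbf x$.
\end{description}

\end{document}
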